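\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Clustering of Eigenvalues on Generic Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study groups of nearly equal Laplace eigenvalues on a flat torus. The Berry--Tabor conjecture predicts that, for every $k$, a generic torus has $k$ distinct eigenvalues within an arbitrarily small fraction of the mean spacing. This has been known only for $k$ bounded in terms of the dimension. We prove it for {\em every} $k$, for almost every flat torus of dimension $d\geq 3$ and for almost every two-dimensional torus with a flux. More generally, every finite pattern occurs in the unfolded spectrum, to any accuracy, with positive upper density. The proof iterates a discrepancy estimate over many scales and computes no higher correlations. The same method shows that if a set has a point in each cell of a $\sqrt N\times\sqrt N$ grid in the unit square, then $c\log\log N$ of its points lie within $o(1/N)$ of the graph of a cubic polynomial.
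\end{abstract}

\maketitle

\section{Introduction}

In quantum mechanics and in number theory one often meets a deterministic sequence whose fine structure appears to be random. A basic example is the spectrum of a flat torus. Up to the factor $4\pi^2$, the Laplace eigenvalues of a $d$-dimensional flat torus are the numbers $Q(m)$, $m\in\Z^d$, where $Q$ is a positive definite quadratic form. If the torus carries a {\em flux} $x\in\R^d$, that is, if the boundary conditions are quasi-periodic, then they are the numbers $Q(m+x)$. We consider two families:
\begin{enumerate}
\item[(I)] $d\geq 3$ and $x=0$, with parameter $Q$;
\item[(II)] $d=2$, with parameter $(Q,x)$.
\end{enumerate}
The words ``almost every'' refer to Lebesgue measure on the parameters.

To compare eigenvalues on the scale of their mean spacing, set
$$
\Lambda_Q(p)\,\,:=\,\,c_d\,(\det Q)^{-1/2}\,Q(p)^{d/2},
$$
where $c_d$ is half the volume of the unit ball in case (I), and $c_2=\pi$ in case (II). The {\em unfolded spectrum} $\Lambda_1<\Lambda_2<\cdots$ consists of the distinct values of $\Lambda_Q(m+x)$, $m\in\Z^d$. For almost every parameter the only coincidences among these values are $Q(m)=Q(-m)$ in case (I), and therefore $\Lambda_j\sim j$.

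The {\em Berry--Tabor conjecture} \cite{BT} asserts that for generic parameters the sequence $\{\Lambda_j\}$ has the local statistics of a Poisson process. One of its simplest consequences is that
\begin{equation}\label{eq:cluster}
\liminf_{j\to\infty}\,(\Lambda_{j+k}-\Lambda_j)\,\,=\,\,0\qquad\mbox{for every } k\geq 1.
\end{equation}
For the primes, normalized to have mean spacing one, the corresponding statement follows from the theorem of Maynard and Tao \cite{May}. Our objective is to prove (\ref{eq:cluster}) for flat tori.

The known cases of (\ref{eq:cluster}) come from correlation functions. Sarnak \cite{Sar} showed that the pair correlation of almost every two-dimensional torus is Poissonian, and Eskin, Margulis and Mozes \cite{EMM} obtained this under a Diophantine condition. The pair correlation is also known for tori with flux \cite{Mar,MM} and, by recent work of Kim, Marklof and Welsh \cite{KMW}, for three-dimensional Diophantine boxes. These results concern $k=1$. Aistleitner, Blomer and Radziwi{\l}{\l} \cite{ABR} evaluated the triple correlation of two-dimensional tori on average, which concerns $k=2$. VanderKam \cite{Van} proved that the $(k+1)$-point correlation of almost every torus is Poissonian provided $d\geq 2(k+1)$; see \cite{BL} for diagonal forms. In all of this work $k$ is bounded in terms of $d$, and as far as we know (\ref{eq:cluster}) has been open in every fixed dimension.

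There is a reason for this restriction. The tori of a given dimension depend on finitely many parameters, and averaging over them can make only boundedly many eigenvalues independent. Such limited independence does not force large clusters.

\begin{example}\label{ex:ff}
Let $q$ be a prime and let $P$ be a uniformly random polynomial of degree at most three over $\mathbb F_q$. Each of the $q$ events $P(x)=x^4$, $x\in\mathbb F_q$, has probability $1/q$, and any four of them are independent. Hence the first four moments of the number of solutions tend to the Poisson moments as $q\to\infty$. Nevertheless there are never more than four solutions.
\end{example}

The spectrum of a torus does not behave in this way. Given $s=(s_1,\ldots,s_k)\in\R^k$ and $\eps>0$, let $\mathcal J(s,\eps)$ be the set of $j$ for which each of the intervals
$$
(\Lambda_j+s_i-\eps,\ \Lambda_j+s_i+\eps),\qquad i=1,\ldots,k,
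$$
contains a term of the unfolded spectrum. Our main result is the following.

\begin{theorem}\label{th:main}
In each of the cases {\rm (I)} and {\rm (II)}, the following holds for almost every parameter.
\begin{enumerate}
\item[(i)] For every $k\geq1$, $s\in\R^k$ and $\eps>0$,
$$
\limsup_{T\to\infty}\frac1T\,\#\bigl(\mathcal J(s,\eps)\cap[1,T]\bigr)\,\,>\,\,0 .
$$
\item[(ii)] For every $k\geq 1$ and $\eps>0$, the set of $j$ with $\Lambda_{j+k}-\Lambda_j<\eps$ has positive upper density. In particular {\rm (\ref{eq:cluster})} holds.
\end{enumerate}
\end{theorem}

The theorem does not identify the frequency of a pattern, so it does not prove the Berry--Tabor conjecture itself. It also leaves open the case of two-dimensional tori without flux, which have one parameter too few for our method.

The only property of $\Z^d$ needed to produce the patterns is that it meets every sufficiently large ball. Accordingly the method has a purely geometric consequence, which should be compared with Example \ref{ex:ff}.

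\begin{theorem}\label{th:cubic}
There is an absolute constant $c>0$ with the following property. Let $N$ be a sufficiently large perfect square, divide $[0,1]^2$ into $N$ equal squares, and let $Y\subset[0,1]^2$ meet each of them. Then there is a polynomial $P$ of degree at most three, with $|P'|\leq1$ on $[0,1]$, such that
$$
|y-P(x)|\,\,\leq\,\,\frac{1}{N\log N}
$$
for at least $c\log\log N$ points $(x,y)\in Y$.
\end{theorem}

With lines in place of cubics, it is an open question whether there are $N$ points in the unit square with only $O(1)$ of them in each strip of width $1/N$; see Carbery \cite{Car} and Demeter and Zhang \cite{DZ}. Sets with one point in each cell are proposed as candidates in \cite{DZ}. Theorem \ref{th:cubic} rules out all such sets for cubics, but says nothing about lines.

The idea of the proofs is to collect the points of a cluster one at a time. We move a hypersurface so that it passes through a point of our set very near a fixed base point. With these two points held fixed, enough parameters remain to move any two other typical points independently. A second moment computation then shows that a much thinner layer around the new hypersurface, once magnified, again contains a set of small discrepancy, and we repeat the step inside that layer. Later moves are too small to dislodge the points already collected, because those points are so close to the base point. Thus the whole cluster uses up a single parameter, however many points it has.

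Some ingredients have precedents. The second moment computation is a quantitative form of a classical one for stationary line processes (see \cite{Kal} and its references), and close pairs are controlled by an energy, as in Kaufman \cite{Kau}. Solan, Solomon and Weiss \cite{SSW} gathered points one at a time by repeated affine rescaling in their solution of a problem of Gowers on Danzer sets.

Section 2 collects notation and elementary estimates. In Section 3 we prove that small discrepancy survives the magnification of a random thin layer. Section 4 contains the iteration and the proof of Theorem \ref{th:cubic}, and Theorem \ref{th:main} is proved in Section 5.

\section{Preliminaries}

{\bf Notation.} Fix $n\geq1$ and set
$$
U:=[0,1)^n,\qquad \Omega:=U\times[-1,1).
$$
Points of $\Omega$ are written $z=(\xi,t)$. We use $|\cdot|$ for the maximum norm of a vector and for the Lebesgue measure of a set, and $|\cdot|_2$ for the Euclidean norm. Distances are taken in the maximum norm. A {\em box} is a product of intervals. For a function $f$ on a box we put $\|f\|:=\sup|f|+{\rm Lip}(f)$, so that $\|fg\|\leq\|f\|\,\|g\|$. In Sections 2--4 the constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$.

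\medskip
{\bf Discrepancy and energy.} For a finite set $Z\subset\Omega$ and $L\geq1$, define
$$
\Disc_L(Z):=\sup_{B}\left|\frac{\#(Z\cap B)}{L}-|B|\right|,\qquad
I_L(Z):=\frac1{L^2}\sum_{\substack{z,z'\in Z\\ z\neq z'}}|z-z'|^{-3/2},
$$
where $B$ runs over the boxes in $\Omega$.

\begin{lemma}\label{le:grid}
Let $M,H$ be positive integers with $\sqrt M\leq H\leq M$, and let $L:=M^nH$. Divide $\Omega$ into $2L$ cells with side $1/M$ in the $\xi$-directions and $1/H$ in the $t$-direction. Suppose that $Z$ has exactly one point in each cell, and that its points are at mutual distance at least $1/(2M)$. Then
$$
\Disc_L(Z)\ll L^{-1/(2n+2)}\qquad\mbox{and}\qquad I_L(Z)\ll1 .
$$
\end{lemma}
\begin{proof}
The cells meeting the boundary of a box have total volume $O(1/H)$, and $H\geq L^{1/(2n+2)}$. This gives the first bound. For $r\geq1/(2M)$ there are $O((rM)^n(1+rH))$ points of $Z$ within distance $r$ of a given $z\in Z$. Summing over dyadic $r$, we get
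$$
\sum_{z'\neq z}|z-z'|^{-3/2}\ll M^{n+1/2}+M^nH\ll L,
$$
which gives the second bound.
\end{proof}

The integral $I_0:=\int_\Omega\int_\Omega|z-z'|^{-3/2}\,dz\,dz'$ is finite because $n+1\geq2$. Fix a constant $A=A(n)\geq24I_0$ that exceeds the bound for $I_L(Z)$ in Lemma \ref{le:grid}, and set $\kappa:=1/(6n+15)$. We call a finite set $Z\subset\Omega$ {\em $L$-regular} if
$$
\Disc_L(Z)\leq L^{-\kappa}\qquad\mbox{and}\qquad I_L(Z)\leq A .
$$
The sets in Lemma \ref{le:grid} are $L$-regular when $M$ is large. We shall need a crude inequality of Koksma type.

\begin{lemma}\label{le:koksma}
Let $Z$ be $L$-regular, let $B,B'\subset\Omega$ be boxes, and let $f$ and $F$ be Lipschitz functions on $B$ and $B\times B'$. Then
\begin{align*}
\frac1L\sum_{z\in Z\cap B}f(z)&=\int_Bf+O\bigl(\|f\|L^{-\kappa/(n+2)}\bigr),\\
\frac1{L^2}\sum_{z\in Z\cap B}\ \sum_{z'\in Z\cap B'}F(z,z')&=\int_{B\times B'}F+O\bigl(\|F\|L^{-\kappa/(n+2)}\bigr).
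\end{align*}
\end{lemma}
\begin{proof}
Let $h:=L^{-\kappa/(n+2)}$. Cut $B$ into $O(h^{-n-1})$ boxes of diameter at most $h$, and replace $f$ on each by one of its values. Since $\#Z\leq3L$, the total error is $\ll\|f\|(h+h^{-n-1}L^{-\kappa})\ll \|f\|h$. For the second formula, apply the first in each variable.
\end{proof}

{\bf Random affine functions.} Throughout,
$$
a(\xi)=a_0+a_1\xi_1+\cdots+a_n\xi_n
$$
is a random affine function. Its coefficient vector has a fixed smooth radial density, supported so near the origin that $\|a\|\leq1/4$ on $U$.

Let $\rho_\xi$ be the density of $a(\xi)$ and, for $\xi\neq\xi'$, let $\rho_{\xi,\xi'}$ be the density of $(a(\xi),a(\xi'))$. Both have the form $y\mapsto(\det G)^{-1/2}\psi(G^{-1/2}y)$. Here $\psi$ is a fixed smooth compactly supported function, and $G$ is the Gram matrix of the vector $(1,\xi)$, respectively of the vectors $(1,\xi),(1,\xi')$. In the second case $\det G\asymp|\xi-\xi'|^2$. Hence
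\begin{equation}\label{eq:dens}
\rho_\xi+|\nabla\rho_\xi|\ll1,\qquad \rho_{\xi,\xi'}\ll|\xi-\xi'|^{-1},\qquad |\nabla\rho_{\xi,\xi'}|\ll|\xi-\xi'|^{-O(1)},
\end{equation}
where the gradients are taken in all variables, including $\xi$ and $\xi'$.

\medskip
{\bf The spaces of deformations.} Let $W:={\rm span}\{1,\xi_1,g\}$, and let $V$ be the span of all products of an element of $W$ with an affine function. We use three choices of $g$.
\begin{enumerate}
\item[(a)] $n\geq2$ and $g=\xi_2$. Every element of $V$ is a polynomial of degree at most two.
\item[(b)] $n=1$ and $g=\xi^2$. Then $V$ is the space of polynomials of degree at most three.
\item[(c)] $n=1$ and $g=\sqrt{1+\xi^2}$. Then $V$ consists of the functions $v_1(\xi)+(e_1\xi+e_2)\sqrt{1+\xi^2}$, where $v_1$ is a polynomial of degree at most two.
\end{enumerate}
In each case, every $\ell\in W$ with $\|\ell\|=1$ satisfies
\begin{equation}\label{eq:sublevel}
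\bigl|\{\xi\in U:\ |\ell(\xi)|\leq\tau\}\bigr|\,\,\ll\,\,\tau^{1/2}\qquad(\tau>0).
\end{equation}
This is clear in case (a), where $\ell$ is affine. In cases (b) and (c) we have $g''\asymp1$. Comparing the sizes of the three coefficients of $\ell$, we see that one of $|\ell''|$, $|\ell'|$, $|\ell|$ is $\gg1$ on all of $U$, and (\ref{eq:sublevel}) follows.

\section{The discrepancy in a thin layer}

Let $K\leq L$ and let $w$ be a function on $U$. The map
$$
T_w(\xi,t)\,\,:=\,\,\Bigl(\xi,\ \frac LK\bigl(t+w(\xi)\bigr)\Bigr)
$$
magnifies the layer of half-thickness $K/L$ around the graph of $-w$ so that it fills $\Omega$. The next result shows that regularity is reproduced by this operation, with the same constants $\kappa$ and $A$.

\begin{theorem}\label{th:layer}
There are constants $b=b(n)\geq 11$ and $K_0=K_0(n)$ with the following property. Let $K\geq K_0$ and $L\geq K^b$, and let $Z$ be $L$-regular. Let $u$ be a function on $U$ with $\|u\|\leq1/4$, let $\ell\in W$ satisfy $\|\ell\|=1$, and set $w:=u+\ell a$. Then, with probability at least $1/2$, the set
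$$
T_w\bigl(\{(\xi,t)\in Z:\ \ell(\xi)\neq0\}\bigr)
$$
contains a $K$-regular set.
\end{theorem}

\begin{proof}
Note that $\|w\|\leq1/2$. Write $T=T_w$ and set
$$
\delta:=K/L,\qquad J:=\lfloor K^{1/(2n+5)}\rfloor,\qquad s:=J^{-10(2n+5)}.
$$
Then $s\asymp K^{-10}$ and $\delta\leq s$.

Divide $U$ into cubes of side $1/J$, and let $U^*$ be the union of those on which $|\ell|\geq1/J$ everywhere. On the remaining cubes $|\ell|\leq2/J$, so (\ref{eq:sublevel}) gives
\begin{equation}\label{eq:deleted}
|U\setminus U^*|\,\,\ll\,\,J^{-1/2}.
\end{equation}
Put $\Omega^*:=U^*\times[-1,1)$ and $Z':=T(Z)\cap\Omega^*$. It suffices to prove that $Z'$ is $K$-regular with probability at least $1/2$.

For $E\subset\Omega^*$ write $\nu(E):=\#(Z'\cap E)$. Divide $\Omega^*$ into {\em large cubes} of side $1/J$, and these into {\em small cubes} of side $s$. Call two small cubes {\em distant} if their projections to $U$ are at distance at least $s$. Call two distinct points $(\xi,t),(\xi',t')$ {\em close} if $|\xi-\xi'|\leq2s$. Any two distinct points of $\Omega^*$ are close or lie in distant small cubes.

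\medskip
{\em Step 1: distant cubes.} We claim that, if $b$ is large enough, then
\begin{equation}\label{eq:moments}
\begin{aligned}
\EE\,\nu(\sigma)&=K|\sigma|\,\bigl(1+O(1/K)\bigr),\\
\EE\,\nu(\sigma)\nu(\sigma')&=K^2|\sigma||\sigma'|\,\bigl(1+O(1/K)\bigr)
\end{aligned}
\end{equation}
for every small cube $\sigma$ and every pair of distant small cubes $\sigma,\sigma'$.

Write $\sigma=\sigma_0\times I$ with $\sigma_0\subset U^*$, put $B:=\sigma_0\times[-1,1)$, and define $I'$ and $B'$ similarly. For $z=(\xi,t)\in B$ and $z'=(\xi',t')\in B'$ let $F(z,z')$ be the probability that $Tz\in\sigma$ and $Tz'\in\sigma'$. A change of variables gives
$$
F(z,z')=\delta^2\int_{I\times I'}\rho_{\xi,\xi'}\Bigl(\frac{\delta y-t-u(\xi)}{\ell(\xi)},\frac{\delta y'-t'-u(\xi')}{\ell(\xi')}\Bigr)\frac{dy\,dy'}{|\ell(\xi)\ell(\xi')|}.
$$
On $B\times B'$ we have $|\ell(\xi)|,|\ell(\xi')|\geq1/J$ and $|\xi-\xi'|\geq s$. So (\ref{eq:dens}) yields $\|F\|\ll\delta^2K^{O(1)}$, with an exponent independent of $b$.

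For every value of $a$, the set $T^{-1}\sigma$ lies in $B$, because $|w|\leq1/2$ and $\delta<1/2$, and it has volume $\delta|\sigma|$. The same is true for $\sigma'$. By Fubini's theorem, $\int_{B\times B'}F=\delta^2|\sigma||\sigma'|$. Lemma \ref{le:koksma} now gives
$$
\EE\,\nu(\sigma)\nu(\sigma')=\sum_{z\in Z\cap B}\ \sum_{z'\in Z\cap B'}F(z,z')
=K^2|\sigma||\sigma'|+O\bigl(K^{O(1)}L^{-\kappa/(n+2)}\bigr).
$$
Since $|\sigma|=|\sigma'|=s^{n+1}$ and $L\geq K^b$, the second formula in (\ref{eq:moments}) holds for large $b$. The first is obtained in the same way, using $\rho_\xi$. We fix such a $b$.

\medskip
{\em Step 2: close pairs.} Let $\Pi$ be the number of ordered close pairs in $Z'$. We claim that
\begin{equation}\label{eq:close}
\EE\,\Pi\,\,\ll\,\,K^{-2}.
\end{equation}
Since $T$ preserves $\xi$, each such pair is the image of a close pair $z=(\xi,t)$, $z'=(\xi',t')$ in $Z\cap\Omega^*$. If both $Tz$ and $Tz'$ lie in $\Omega$, then $|t+w(\xi)|\leq\delta$ and $|t'+w(\xi')|\leq\delta$. This forces
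\begin{equation}\label{eq:near}
|z-z'|\,\,\leq\,\,2\delta+|\xi-\xi'|\,\,\leq\,\,4s.
\end{equation}
It also confines each of $a(\xi)$ and $a(\xi')$ to a fixed interval of length at most $2J\delta$. By (\ref{eq:dens}) and (\ref{eq:near}), the probability of this event is
$$
\ll\,\min\Bigl\{J\delta,\frac{J^2\delta^2}{|\xi-\xi'|}\Bigr\}\,\ll\,\frac{J^2\delta^2}{|z-z'|}\,\ll\,\frac{J^2\delta^2s^{1/2}}{|z-z'|^{3/2}} .
$$
Summing over $z\neq z'$, we obtain $\EE\,\Pi\ll J^2K^2s^{1/2}I_L(Z)\ll K^{-2}$.

\medskip
{\em Step 3: the discrepancy of $Z'$.} Let $C$ be a large cube. By (\ref{eq:moments}) and (\ref{eq:close}),
\begin{align*}
\EE\,\nu(C)&=K|C|\bigl(1+O(1/K)\bigr),\\
\EE\,\nu(C)^2&\leq \EE\,\nu(C)+O(K^{-2})+K^2|C|^2\bigl(1+O(1/K)\bigr).
\end{align*}
Therefore $\EE(\nu(C)-K|C|)^2\ll K|C|$. By Chebyshev's inequality, the estimate
\begin{equation}\label{eq:count}
\bigl|\nu(C)-K|C|\bigr|\,\,\leq\,\,K|C|/J
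\end{equation}
fails with probability $O(J^{n+3}/K)$. There are at most $2J^{n+1}$ large cubes. So (\ref{eq:count}) holds for all of them outside an event of probability $O(J^{2n+4}/K)=O(1/J)$.

Suppose that it does. The large cubes meeting the boundary of a given box have total volume $O(1/J)$. Together with (\ref{eq:deleted}) this gives
$$
\Disc_K(Z')\,\,\ll\,\,J^{-1/2}\,\,\ll\,\,K^{-1/(4n+10)} .
$$
As $\kappa<1/(4n+10)$, we have $\Disc_K(Z')\leq K^{-\kappa}$ when $K_0$ is large.

\medskip
{\em Step 4: the energy of $Z'$.} If $\Pi=0$, then
$$
I_K(Z')\,\,\leq\,\,S\,\,:=\,\,\frac1{K^2}\sum_{\sigma,\sigma'\ {\rm distant}}\frac{\nu(\sigma)\nu(\sigma')}{\dist(\sigma,\sigma')^{3/2}} .
$$
For distant $\sigma,\sigma'$ and any $z\in\sigma$, $z'\in\sigma'$ we have $|z-z'|\leq3\dist(\sigma,\sigma')$. Hence (\ref{eq:moments}) gives $\EE S\leq3^{3/2}(1+O(1/K))I_0\leq6I_0$ when $K_0$ is large. By Markov's inequality, $S>A$ has probability at most $1/4$.

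Combining Steps 2--4, we find that $Z'$ fails to be $K$-regular with probability at most $1/4+O(1/J)$. This is at most $1/2$ when $K_0$ is large.
\end{proof}

\section{The proof of Theorem \ref{th:cubic}}

Both theorems rest on the following lemma, which holds for each of the choices (a), (b) and (c).

\begin{lemma}\label{le:pattern}
There are constants $\theta=\theta(n)\in(0,1)$ and $K_1=K_1(n)\geq \max\{2,K_0\}$ with the following property. Let $k\geq0$, $0<\eps\leq1$ and $h_1,\ldots,h_k\in[-1/\eps,1/\eps]$. Suppose that $Z$ is $L$-regular, where
$$
L^{\theta^k}\,\,\geq\,\,K_1/\eps .
$$
Then there are $v\in V$ with $v(0)=0$ and $\|v\|\leq1$, and distinct points $(\xi^{(i)},t_i)\in Z$, such that
$$
|\xi^{(i)}|\leq\eps\qquad\mbox{and}\qquad\bigl|L\bigl(t_i+v(\xi^{(i)})\bigr)-h_i\bigr|\leq\eps,\qquad i=1,\ldots,k.
$$
\end{lemma}

\begin{proof}
Set $\gamma:=\kappa/(2n+2)$ and $\theta:=\min\{1/b,\gamma/2\}$. We use induction on $k$. For $k=0$ take $v=0$. Let $k\geq1$, and put
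$$
r:=L^{-\gamma},\qquad K:=L^\theta .
$$
Then $L\geq K^b$, $r\leq K^{-2}$, and
$$
K\,\,\geq\,\,K^{\theta^{k-1}}\,\,=\,\,L^{\theta^k}\,\,\geq\,\,K_1/\eps .
$$
If $K_1$ is large in terms of $n$, we also have $K/L\leq r/16$ and $L^{-\kappa/2}/16>L^{-\kappa}$.

We first capture one point. The box $[r,2r]^n\times[0,r/16]$ has volume $L^{-\kappa/2}/16$, which exceeds $\Disc_L(Z)$. So it contains a point $(\eta,\tau)\in Z$. Define
$$
u(\xi)\,\,:=\,\,\Bigl(\frac{h_k}{L}-\tau\Bigr)\frac{\xi_1}{\eta_1}.
$$
Since $|h_k|\leq K$, the coefficient of $\xi_1$ is at most $1/8$ in absolute value, and so $\|u\|\leq1/4$. Since $\dim W=3$, there is $\ell\in W$ with $\|\ell\|=1$ and $\ell(0)=\ell(\eta)=0$. For every $a$, the function $w=u+\ell a$ lies in $V$ and satisfies
\begin{equation}\label{eq:pinned}
\|w\|\leq1/2,\qquad w(0)=0,\qquad L\bigl(\tau+w(\eta)\bigr)=h_k .
\end{equation}
By Theorem \ref{th:layer} we can choose $a$ so that $T_w(Z\setminus\{(\eta,\tau)\})$ contains a $K$-regular set $Z'$.

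Now apply the induction hypothesis to $Z'$ and $h_1,\ldots,h_{k-1}$. It provides $v'\in V$ with $v'(0)=0$ and $\|v'\|\leq1$, and distinct points
$$
(\xi^{(i)},t_i')=T_w(\xi^{(i)},t_i)\in Z',\qquad i=1,\ldots,k-1,
$$
where $(\xi^{(i)},t_i)\in Z\setminus\{(\eta,\tau)\}$. Set
$$
v:=w+\frac KL\,v',\qquad(\xi^{(k)},t_k):=(\eta,\tau).
$$
Then $v\in V$, $v(0)=0$ and $\|v\|\leq1$. For $i<k$ we have
$$
L\bigl(t_i+v(\xi^{(i)})\bigr)=K\bigl(t_i'+v'(\xi^{(i)})\bigr),
$$
which is within $\eps$ of $h_i$. Finally $|\eta|\leq2r\leq\eps$, and by (\ref{eq:pinned}),
$$
\bigl|L\bigl(\tau+v(\eta)\bigr)-h_k\bigr|=K\,|v'(\eta)-v'(0)|\leq2rK\leq2/K\leq\eps .
$$
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cubic}]
Take $n=1$ and the choice (b). Let $Y'$ be the image of $Y$ under $(x,y)\mapsto(x,2y-1)$, and let $M:=\lfloor\sqrt N/8\rfloor$. Divide $\Omega$ into squares of side $1/M$. In each of them, the concentric closed square of half the side has side at least $4/\sqrt N$, and so contains a point of $Y'$. Select one such point from each. By Lemma \ref{le:grid} with $H=M$, the selected points form an $L$-regular set, where $L=M^2\geq N/100$.

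Put
$$
\eps:=\frac1{100\log N},\qquad k:=\Bigl\lfloor\frac{\log\log N}{2\log(1/\theta)}\Bigr\rfloor .
$$
For large $N$ we have $L^{\theta^k}\geq\exp(\frac12\sqrt{\log N})\geq K_1/\eps$. Lemma \ref{le:pattern}, with $h_1=\cdots=h_k=0$, gives a polynomial $v$ of degree at most three with $\|v\|\leq 1$, and $k$ points $(x,y)\in Y$ with
$$
|2y-1+v(x)|\,\,\leq\,\,\frac\eps L\,\,\leq\,\,\frac1{N\log N}.
$$
The polynomial $P=(1-v)/2$ has the required properties.
\end{proof}

\section{The proof of Theorem \ref{th:main}}

We treat the two cases together. Write $\alpha=(Q,x)$ for the parameter, with the understanding that $x$ is always $0$ in case (I). The parameters form an open subset of $\R^D$, where $D=d(d+1)/2$ in case (I) and $D=5$ in case (II). We take $n=d-1$, with the choice (a) in case (I) and the choice (c) in case (II).

Fix $h_1,\ldots,h_k\in\R$ and $\eps>0$. Let $G(\alpha)$ be the set of $X>0$ such that each of $X+h_1,\ldots,X+h_k$ is at distance less than $\eps$ from the unfolded spectrum of $\alpha$. Define
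$$
X_R(Q):=c_d(\det Q)^{-1/2}R^d,\qquad \G_R:=\{\alpha:\ X_R(Q)\in G(\alpha)\}.
$$
Thus $\G_R$ is the open set of parameters for which the pattern occurs at the level $Q=R^2$. Let $B_R$ be the ball of radius $R^{-1/4}$ about the origin of $\R^D$.

\begin{lemma}\label{le:local}
For every parameter $\alpha_0=(Q_0,x_0)$,
$$
\liminf_{R\to\infty}\frac{|\G_R\cap(\alpha_0+B_R)|}{|B_R|}\,\,>\,\,0 .
$$
\end{lemma}

\begin{proof}
In this proof $R$ is large, and constants may depend on $\alpha_0$, $\eps$ and the $h_i$. After a linear change of variables in $\R^d$ we have $Q_0(p)=|p|_2^2$, and $\Z^d$ becomes a lattice $\Gamma$. The parameters are changed by a fixed invertible linear map, and we use the same letters for them.

\medskip
{\em Step 1: a stable condition.} Put $\mu:=\frac d2X_1(Q_0)$. If $Q=Q_0+o(1)$ and $Q(p)-R^2=O(R^{2-d})$, then
$$
\Lambda_Q(p)-X_R(Q)=X_R(Q)\Bigl(\frac{Q(p)^{d/2}}{R^d}-1\Bigr)=\mu R^{d-2}\bigl(Q(p)-R^2\bigr)+o(1).
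$$
Let $\mathcal H$ be the set of $(Q,x)\in\alpha_0+\frac12B_R$ for which there are $p^{(1)},\ldots,p^{(k)}\in\Gamma+x$ with
\begin{equation}\label{eq:hit}
\bigl|\mu R^{d-2}\bigl(Q(p^{(i)})-R^2\bigr)-h_i\bigr|\,\,\leq\,\,\eps/2,\qquad i=1,\ldots,k.
\end{equation}
Let $\mathcal E\subset\R^D$ be the open box on which the coefficients of $Q$ are less than $R^{-d}$ and the coordinates of $x$ are less than $R^{1-d}$ in absolute value. The points in (\ref{eq:hit}) satisfy $|p^{(i)}|\ll R$. Hence changing the parameter by an element of $c_1\mathcal E$, where $0<c_1\leq 1$, changes $Q(p^{(i)})$ by $O(c_1R^{2-d})$. So there is a constant $c_1>0$ such that
\begin{equation}\label{eq:stable}
\mathcal H+c_1\mathcal E\,\,\subset\,\,\G_R\cap(\alpha_0+B_R).
\end{equation}

\medskip
{\em Step 2: a regular set of lattice points.} For $p=(p',p_d)$ with $p_d>0$, define
$$
\Phi(p)\,\,:=\,\,\Bigl(\frac{p'}{p_d},\ \frac{|p|_2^2-1}{p_d^2}\Bigr).
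$$
This is a diffeomorphism onto $\{(\xi,y):y<1+|\xi|_2^2\}$. The set $(\Gamma+x)/R$ is $O(1/R)$-dense in $\R^d$. So there is a constant $C_0$ such that, for every $x$, each closed cube of side at least $C_0/R$ in $[0,1]^n\times[-1/2,1/2]$ contains a point $\Phi(p/R)$ with $p\in\Gamma+x$.

Let $\lambda>0$ be a small constant, chosen in Step 3, and set
$$
M:=\Bigl\lfloor\frac R{2C_0}\Bigr\rfloor,\qquad H:=\lfloor\lambda R^{-1/4}M\rfloor,\qquad\beta:=\frac HM,\qquad L:=M^nH=\beta M^d .
$$
Divide $U\times[-\beta,\beta)$ into cubes of side $1/M$. From the concentric closed cube of half the side in each of them, select one point $\Phi(p/R)$ with $p\in\Gamma+x$, and write it as $(\xi,\beta t)$. By Lemma \ref{le:grid}, the points $(\xi,t)$ form an $L$-regular set $Z_x$.

For a polynomial $w$ in $\xi$ of degree at most two, let $\tilde w(p):=p_d^2\,w(p'/p_d)$. The map $w\mapsto\tilde w$ is a linear isomorphism onto the space of quadratic forms. If $p$ corresponds to $(\xi,t)\in Z_x$, then
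\begin{equation}\label{eq:chart}
(Q_0+\beta\tilde w)(p)-R^2=\frac{p_d^2}{M^d}\,L\bigl(t+w(\xi)\bigr),\qquad\frac{R^2}{p_d^2}=1+|\xi|_2^2-\beta t .
\end{equation}

\medskip
{\em Step 3: many parameters have a regular layer.} Put $\mu':=\mu(2C_0)^d$. Let $\eps'\in(0,1]$ be a small constant, chosen in Step 4, with $|h_i|/\mu'\leq1/\eps'$ for all $i$. Set $K:=(K_1/\eps')^{\theta^{-k}}$. It is important that $K$ does not depend on $R$.

Let $\mathcal R$ be the set of parameters $(Q_0+\beta\tilde w,x)$ such that $\|w\|\leq1/2$, $|x-x_0|\leq\beta$, and $T_w(Z_x)$ contains a $K$-regular set. Since $\beta\leq\lambda R^{-1/4}$, we can fix $\lambda$, depending only on $\alpha_0$, so that $\mathcal R\subset\alpha_0+\frac14B_R$.

Fix $x$ with $|x-x_0|\leq\beta$. Apply Theorem \ref{th:layer} with $\ell=1$ to each polynomial $u$ of degree at most two with $\|u\|\leq1/4$, and integrate over $u$. By Fubini's theorem and translation invariance, the set of $w$ with $(Q_0+\beta\tilde w,x)\in\mathcal R$ has at least half the measure of $\{u:\|u\|\leq1/4\}$. Hence the slice of $\mathcal R$ over $x$ has measure $\gg\beta^{d(d+1)/2}$. It follows that
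\begin{equation}\label{eq:many}
\mbox{every open set containing $\mathcal R$ has measure }\gg\beta^D\gg|B_R| .
\end{equation}

\medskip
{\em Step 4: each such parameter is near $\mathcal H$.} We claim that
\begin{equation}\label{eq:cover}
\mathcal R\,\,\subset\,\,\mathcal H+C_1\mathcal E
\end{equation}
for some constant $C_1$. Let $(Q,x)\in\mathcal R$, with $Q=Q_0+\beta\tilde w$. Apply Lemma \ref{le:pattern} to a $K$-regular subset of $T_w(Z_x)$, with the numbers $h_i/\mu'$ and the accuracy $\eps'$. We obtain $v\in V$ with $\|v\|\leq1$ and points $(\xi^{(i)},t_i)\in Z_x$ with $|\xi^{(i)}|\leq\eps'$, such that the numbers
$$
y_i\,\,:=\,\,L\bigl(t_i+w(\xi^{(i)})\bigr)+Kv(\xi^{(i)})
$$
satisfy $|y_i-h_i/\mu'|\leq\eps'$. We now convert $v$ into a change of the parameter. For a given $i$, write $\xi=\xi^{(i)}$, and let $p\in\Gamma+x$ be the point corresponding to $(\xi^{(i)},t_i)$.

In case (I), set $Q':=Q+KM^{-d}\tilde v$ and $e:=0$. By (\ref{eq:chart}),
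$$
Q'(p)-R^2=p_d^2M^{-d}y_i .
$$

In case (II), write $v=v_1+(e_1\xi+e_2)\sqrt{1+\xi^2}$, where $e_1$, $e_2$ and the coefficients of $v_1$ are $O(1)$. Set
$$
Q':=Q+KM^{-2}\tilde v_1,\qquad e:=\tfrac12KRM^{-2}(e_1,e_2).
$$
Since $Q'=Q_0+O(\beta)$, $|e|\ll1/R$ and $|p|\ll R$, we have
$$
Q'(p+e)=Q'(p)+2\langle e,p\rangle+O(\beta).
$$
By the second identity in (\ref{eq:chart}),
$$
2\langle e,p\rangle=\frac{Kp_2^2}{M^2}(e_1\xi+e_2)\frac R{p_2}=\frac{Kp_2^2}{M^2}(e_1\xi+e_2)\sqrt{1+\xi^2}+O(\beta).
$$
Together with the first identity this gives $Q'(p+e)-R^2=p_2^2M^{-2}y_i+O(\beta)$.

In both cases, since $R/M\to2C_0$, we arrive at
$$
\mu R^{d-2}\bigl(Q'(p+e)-R^2\bigr)=\frac{\mu'y_i}{1+|\xi|_2^2}+o(1)=h_i+O(\eps')+o(1).
$$
The constant in $O(\eps')$ does not depend on $\eps'$ or $K$, and the term $o(1)$ is uniform on $\mathcal R$. Fix $\eps'$ so small that the term $O(\eps')$ is at most $\eps/4$. Then $(Q',x+e)$ satisfies (\ref{eq:hit}) for large $R$. It differs from $(Q,x)$ by an element of $C_1\mathcal E$, where $C_1\ll K$. In particular it lies in $\alpha_0+\frac12B_R$, and so it belongs to $\mathcal H$. This proves (\ref{eq:cover}).

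\medskip
{\em Step 5: conclusion.} Choose a maximal family of disjoint translates of $c_1\mathcal E$ centered at points of $\mathcal H$. The translates of $(C_1+2c_1)\mathcal E$ with the same centers cover $\mathcal H+C_1\mathcal E$. By (\ref{eq:many}) and (\ref{eq:cover}),
$$
|\mathcal H+c_1\mathcal E|\,\,\geq\,\,\Bigl(\frac{c_1}{C_1+2c_1}\Bigr)^D|\mathcal H+C_1\mathcal E|\,\,\gg\,\,|B_R| .
$$
The lemma now follows from (\ref{eq:stable}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $S_0$ be the Borel set of parameters $\alpha$ for which $|G(\alpha)\cap[0,X]|=o(X)$ as $X\to\infty$. We show that $S_0$ is a null set. Suppose instead that it contains a compact set $S$ of positive measure.

For $\tau>0$, replacing $Q$ by $\tau Q$ does not change the unfolded spectrum, whereas $X_R(\tau Q)=\tau^{-d/2}X_R(Q)$. Thus, if $(Q,x)\in S_0$ and $I\subset(0,\infty)$ is a compact interval, then the measure of $\{\tau\in I:(\tau Q,x)\in\G_R\}$ tends to $0$ as $R\to\infty$. Using polar coordinates in $Q$ and dominated convergence, we obtain $|S\cap\G_R|\to0$.

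Let $\varphi_R:=|B_R|^{-1}{\bf 1}_{B_R}$. These functions are even and form an approximate identity, so
$$
\int_S{\bf 1}_{\G_R}*\varphi_R\,=\,\int_{\G_R}{\bf 1}_S*\varphi_R\,\leq\,|S\cap\G_R|+\|{\bf 1}_S*\varphi_R-{\bf 1}_S\|_{L^1}\,\longrightarrow\,0 .
$$
On the other hand, Lemma \ref{le:local} says that $\liminf_{R\to\infty}{\bf 1}_{\G_R}*\varphi_R>0$ at every point of $S$. This contradicts Fatou's lemma.

We apply this to all rational $h_1,\ldots,h_k$ and $\eps$, for all $k$, and then approximate real patterns by rational ones. It follows that, for almost every $\alpha$, the set $G(\alpha)$ has positive upper density for every finite pattern and every accuracy. We may also assume that $\Lambda_j\sim j$.

To prove (i), use the pattern $(0,s_1,\ldots,s_k)$ with accuracy $\eps/2$. Every $X\in G(\alpha)$ is within $\eps/2$ of some $\Lambda_j$, and this $j$ belongs to $\mathcal J(s,\eps)$. Hence, for every $X_0>0$,
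$$
|G(\alpha)\cap[0,X_0]|\,\,\leq\,\,\eps\cdot\#\{j\in\mathcal J(s,\eps):\ \Lambda_j\leq X_0+\eps\}.
$$
Since $\Lambda_j\sim j$, this gives (i).

For (ii), apply (i) with $s_i=i\eps/(k+1)$ and with $\eps/(2k+2)$ in place of $\eps$. The resulting $k$ intervals are disjoint and lie in $(\Lambda_j,\Lambda_j+\eps)$. If each of them contains a term of the spectrum, then $\Lambda_{j+k}-\Lambda_j<\eps$.
\end{proof}

\end{document}
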